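# A short proof of Tserunyan's finite generator theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tserunyan proved that a continuous action of a countable group on a σ-compact space with no invariant probability measure has a 32-generator. We give a short, self-contained proof that yields a 6-generator. The idea is to define the density of a set once, on the shift $2^G$, so that every failure of additivity or invariance is detected by one fixed subset of $3^G$. A final section, not needed for this proof, removes the topological hypothesis, with 8 in place of 6.

## 1. Introduction

Let $G$ be a countable group. A *$G$-space* is a standard Borel space with a Borel action of $G$. A *$k$-generator* is a Borel partition into at most $k$ sets whose translates generate the Borel σ-algebra. A *σ-compact realization* is a Hausdorff, second countable, σ-compact topology that induces the Borel structure and makes the action continuous.

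**Theorem A.** *If a $G$-space has a σ-compact realization and no invariant Borel probability measure, then it has a 6-generator.*

**Previous results.** Weiss [W], for $G=\mathbb Z$, and Jackson, Kechris and Louveau [JKL], in general, asked whether every $G$-space without an invariant probability measure has a finite generator. Tserunyan [T] proved Theorem A with 32 in place of 6. Hochman [H] obtained a 2-generator for $G=\mathbb Z$ with no topological hypothesis, by a long argument using orbit statistics and entropy. An unpublished extension of his theorem to all countable groups is credited to Hochman and Seward (see [FKSV]); I know of no publicly available proof of it. To my knowledge, Sections 2–5 of [T] are the only published proof of Tserunyan's theorem for general $G$.

**What is new.** We keep Tserunyan's strategy of producing either a generator or a finitely additive invariant measure. Lemma 1 is a version of her coding by traveling sets, written with the "allocations" of [MW]. Lemma 2 is the classical greedy comparison used in [N], [BK] and [T]. The simplification comes from two changes.

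1. We measure a set $A$ by comparing $q$ copies of $A$ with copies of the whole space. No auxiliary set is involved. This removes the marker lemma, the fundamental sequence, and the separate treatment of periodic and smooth parts.
2. The density of $A$ is therefore a fixed function of the itinerary of $A$, and its properties need only be checked on $3^G$. This removes the theory of $i$-equidecomposability and $i$-compressibility, together with its uses of analytic separation, uniformization, reflection and Nadkarni's theorem.

Sections 2–4 are the complete proof of Theorem A. They use only the Lusin–Souslin theorem, the Stone space of a Boolean algebra, and Carathéodory's extension theorem. Section 5 uses the same tools to answer the general question, though without reaching the bound 2.

**Theorem B.** *Every $G$-space with no invariant Borel probability measure has an 8-generator.*

**Conventions.** Let $e$ be the identity of $G$, and fix an enumeration of $G$. Our constructions quantify only over countable sets, so they produce Borel sets and maps. The shift action on $k^G$ is $(hy)(g)=y(gh)$. A Borel coloring $c:X\to k$ has the equivariant *itinerary map*
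$$\pi_c:X\to k^G,\qquad \pi_c(x)(g)=c(gx).$$
We write $\pi_A$ when $c$ is the indicator function of $A$. Injective Borel maps send Borel sets to Borel sets (Lusin–Souslin, [K, 15.1]), so $c$ defines a generator whenever $\pi_c$ is injective.

## 2. Coding

Call a $G$-space $Y$ *compressible* if there is a Borel map $p:Y\to Y$, with $p(y)\in Gy$ for all $y$, such that every orbit contains a point with infinitely many preimages. This is a convenient form of the usual notion, and we use only this definition.

Among the invariant Borel subsets of a $G$-space, the compressible ones are closed under taking subsets and countable unions. For unions, first make the sets disjoint. We say that a statement holds *almost everywhere* (a.e.) if it holds outside a compressible invariant Borel set.

**Lemma 1.** *If a $G$-space $X$ has an equivariant Borel map $\pi$ into a compressible invariant Borel set $Y\subseteq k^G$, then $X$ has a $2k$-generator.*

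*Proof.* Let $p$ witness compressibility, and let $\gamma(y)$ be the first $g\in G$ with $gy=p(y)$. Then $\gamma$ maps $p^{-1}(y)$ bijectively onto
$$I(y)=\{g\in G:\gamma(g^{-1}y)=g\}.$$
List $I(y)$ in order as a finite or infinite sequence $g_0(y),g_1(y),\dots$.

The points $z=g_n(\pi x)^{-1}x$ are distinct for distinct pairs $(n,x)$. Indeed, $\gamma(\pi z)=g_n(\pi x)$, so $z$ determines first $x=\gamma(\pi z)z$ and then $n$. Let $U_0,U_1,\dots$ be Borel sets separating the points of $X$, and put
$$B=\{g_n(\pi x)^{-1}x:\ x\in U_n,\ n<|I(\pi x)|\}.$$
Thus $x\in U_n$ if and only if $g_n(\pi x)^{-1}x\in B$, whenever $g_n(\pi x)$ is defined.

The pair $(\pi,\pi_B)$ is the itinerary map of the $2k$-coloring $x\mapsto(\pi(x)(e),1_B(x))$. Suppose it takes the same value at $x$ and $x'$. Translating both points by one group element, we may assume that $I(\pi x)$ is infinite. Then $x\in U_n\iff x'\in U_n$ for every $n$, so $x=x'$. ∎

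## 3. Density

A *stack* over a $G$-space $Y$ is a Borel subset of $Y\times L$, where $L$ is a countable set of levels. Borel subsets of $Y$ are stacks with one level. The sum of countably many stacks is their union after placing them on disjoint sets of levels. For $n\in\mathbb N\cup\{\infty\}$, the stack $nA$ is the sum of $n$ copies of $A$. We also allow $n$ to be an invariant Borel function, meaning $n(y)$ copies over the orbit of $y$.

Write $A\preceq B$ if there is a Borel injection $A\to B$ of the form
$$(y,i)\mapsto\big(g(y,i)\,y,\ j(y,i)\big),$$
where $g(y,i)\in G$ and $j(y,i)$ are Borel functions. This relation is transitive and respects sums. It also *pulls back* along any equivariant Borel map $\pi:X\to Y$: the map
$$(x,i)\mapsto\big(g(\pi x,i)\,x,\ j(\pi x,i)\big)$$
witnesses $\pi^{-1}A\preceq\pi^{-1}B$. It is injective because its value determines $(\pi x,i)$, hence $g(\pi x,i)$, hence $x$.

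**Lemma 2 (dividing $B$ by $A$).** *For stacks $A,B$ over $Y$ there is an invariant Borel function $n:Y\to\mathbb N\cup\{\infty\}$ such that $nA\preceq B$, and $B\preceq(n+1)A$ over the set $\{n<\infty\}$.*

*Proof.* Pack copies number $0,1,2,\dots$ of $A$ into $B$, one copy after another. To pack a copy, run through a list of all triples $(g,i,j)$, where $g\in G$ and $i,j$ are levels. At step $(g,i,j)$, send each still unplaced point $(y,i)$ of the copy to $(gy,j)$, provided this is a still unoccupied point of $B$. Each step is injective.

Let $n(y)$ be the number of the first copy left with an unplaced point over $Gy$, or $\infty$ if there is none. Then $nA\preceq B$. If $(y,i)$ is left unplaced in copy $n$, then each point $(gy,j)$ of $B$ was already occupied at step $(g,i,j)$ for that copy. So over this orbit the copies $0,\dots,n$ fill $B$. The inverse of the packing gives $B\preceq(n+1)A$. ∎

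**Lemma 3.**

(a) *If $A\subseteq Y$ is Borel and $\infty A\preceq bY$ for some $b\in\mathbb N$, then $GA$ is compressible.*

(b) *If $a,b:Y\to\mathbb N$ are invariant Borel functions and $aY\preceq bY$, then $a\le b$ a.e.*

*Proof.* (a) Let $f:A\times\mathbb N\to Y\times\{0,\dots,b-1\}$ be the injection. For $j<b$, put $p_j(z)=y$ if $(z,j)=f(y,t)$ for some $(y,t)$, and $p_j(z)=z$ otherwise. The orbits containing a point with infinitely many $p_j$-preimages form a compressible set $Y_j$. By the pigeonhole principle, each $y\in A$ lies in some $Y_j$.

(b) It suffices to show that $Y$ is compressible when $a>b$ are constants. Regard the injection $f$ as a self-map of $Y\times\{0,\dots,a-1\}$. Its range misses level $b$, so $(y,t)\mapsto f^{t+1}(y,b)$ is injective on $Y\times\mathbb N$. Thus $\infty Y\preceq bY$, and (a) applies. ∎

We now define density. Let $\Omega=2^G$ and $C=\{\omega\in\Omega:\omega(e)=1\}$. For each $q\ge1$, divide $qC$ by $\Omega$ and truncate the quotient at $q$. This gives an invariant Borel function $n_q:\Omega\to\{0,\dots,q\}$ with
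$$n_q\Omega\preceq qC\preceq(n_q+1)\Omega .$$
Fix these functions once and for all. For a Borel subset $A$ of any $G$-space $Y$, define invariant Borel functions on $Y$ by
$$[qA]=n_q\circ\pi_A,\qquad d_A=\limsup_{q\to\infty}\frac{[qA]}q\in[0,1].$$
Pulling back along $\pi_A$ gives
$$[qA]\,Y\preceq qA\preceq([qA]+1)\,Y. \tag{1}$$
The value $d_A(y)$ depends only on the itinerary $\pi_A(y)$. Hence, for every equivariant Borel map $\pi:X\to Y$,
$$d_{\pi^{-1}A}=d_A\circ\pi. \tag{2}$$
In particular, restricting to an invariant subset does not change densities.

**Lemma 4.** *The following hold for Borel subsets of any $G$-space $Y$.*

(a) *If $\pi_A(y)$ has a finite orbit $O$, then $d_A(y)=|C\cap O|/|O|$. In particular, $d_Y=1$.*

(b) *If $A_1+\dots+A_s\preceq B_1+\dots+B_t$, then $\sum_i d_{A_i}\le\sum_j d_{B_j}$ a.e.*

(c) *$d_A>0$ a.e. on $GA$.*

*Proof.* (a) Counting points over $O$ gives $n_q|O|\le q|C\cap O|\le(n_q+1)|O|$.

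(b) For any $A$ and all $q,r\geq 1$, (1) gives $r[qA]Y\preceq rqA\preceq q([rA]+1)Y$. By Lemma 3(b),
$$\frac{[qA]}q\le\frac{[rA]+1}r\quad\text{a.e.}$$
So the limsup defining $d_A$ is a.e. a limit. In the same way, (1), the hypothesis and Lemma 3(b) give
$$\sum_i[qA_i]\le\sum_j([qB_j]+1)\quad\text{a.e.}$$
Divide by $q$ and let $q\to\infty$.

(c) Divide $Y$ by $A$, with quotient $n$. The set $GA\cap\{n=\infty\}$ is compressible by Lemma 3(a). For finite $k$, over $\{n=k\}$ we have $Y\preceq(k+1)A$. So $1\le(k+1)d_A$ a.e. there, by (a) and (b). ∎

## 4. Proof of Theorem A

**Proposition 5.** *Let $\mathcal A$ be a countable $G$-invariant algebra of Borel subsets of a $G$-space $X$. There is an invariant Borel set $W\subseteq X$ such that:*

(i) *$W$ has an equivariant Borel map into a compressible invariant Borel subset of $3^G$;*

(ii) *for each $x\notin W$, the function $m_x(A)=d_A(x)$ is an invariant finitely additive probability measure on $\mathcal A$, and $m_x(A)>0$ whenever $A$ meets $Gx$.*

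*Proof.* Let $D_i=\{y\in3^G:y(e)=i\}$. By Lemma 4, there is a compressible invariant Borel set $Z\subseteq3^G$ outside which
$$d_{D_0\cup D_1}=d_{D_0}+d_{D_1},\qquad d_{gD_0}=d_{D_0}\ \ (g\in G),\qquad d_{D_0}>0\text{ on }GD_0. \tag{3}$$
List the itinerary maps of all colorings $X\to3$ with color classes in $\mathcal A$ as $\pi_0,\pi_1,\dots$, and put $W=\bigcup_n\pi_n^{-1}Z$.

For (i), send $x\in W$ to $\pi_n(x)$, where $n$ is least with $\pi_n(x)\in Z$. This $n$ is constant on orbits, so the map is equivariant.

For (ii), let $x\notin W$ and let $A,B\in\mathcal A$ be disjoint. Let $c$ equal $0$ on $A$, $1$ on $B$, and $2$ elsewhere. Then $\pi_c(x)\notin Z$. By (2), the statements (3) at $\pi_c(x)$ say that $m_x(A\cup B)=m_x(A)+m_x(B)$, that $m_x(gA)=m_x(A)$, and that $m_x(A)>0$ if $x\in GA$. Finally, $m_x(X)=1$ by Lemma 4(a). ∎

Let $S$ be the Stone space of ultrafilters on $\mathcal A$. It is compact and metrizable, its clopen sets are the sets $\widehat A=\{u:A\in u\}$ for $A\in\mathcal A$, and $G$ acts on it by homeomorphisms. For $x\notin W$, compactness makes $\widehat A\mapsto m_x(A)$ a premeasure. It extends uniquely to a Borel probability measure $\mu_x$ on $S$, which is invariant by uniqueness.

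*Proof of Theorem A.* Fix a σ-compact realization of $X$. Take $\mathcal A$ to contain a countable base and countably many compact sets covering $X$. If $W=X$, then Lemma 1 gives a 6-generator. Suppose instead that there is some $x\notin W$. We construct an invariant probability measure on $X$.

Let $S_0\subseteq S$ be the open invariant set of ultrafilters that contain a compact set. Some compact member of $\mathcal A$ contains $x$, so $\mu_x(S_0)>0$.

Let $u\in S_0$ contain the compact set $K$. By compactness, the closures of the members of $u$ have a common point. Every basic neighborhood of such a point belongs to $u$, since otherwise its closed complement would. As $X$ is Hausdorff, the point is unique. Call it $\lambda(u)$.

The map $\lambda:S_0\to X$ is equivariant. It is also continuous. Indeed, if $U$ is an open neighborhood of $\lambda(u)$, compactness gives $A\in u$ with $\overline A\cap K\subseteq U$, and then $\lambda$ maps $\widehat{A\cap K}$ into $U$.

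So $\lambda$ pushes the normalized restriction of $\mu_x$ to $S_0$ forward to an invariant Borel probability measure on $X$. This contradicts the hypothesis. ∎

This completes the proof of Tserunyan's theorem.

## 5. Removing the topological hypothesis

Hochman [H, §1.5] suggested that a failure of countable additivity of Tserunyan's measures might itself be turned into a generator. We do this with the measures $m_x$ to prove Theorem B.

Let $X$ have no invariant Borel probability measure. Call an invariant Borel subset of $X$ *small* if it has an equivariant Borel map into a compressible invariant Borel subset of $2^G\times2^G\cong4^G$. Countable unions of small sets are small, by the least-index argument in Proposition 5. By Lemma 1 it suffices to show that $X$ is small, so we may discard small sets countably many times.

Whenever we construct new subsets of $X$, we apply Proposition 5 to the countable invariant algebra generated by all sets constructed so far, and discard $W$. Thus at every remaining point, density is finitely additive on this algebra and positive on its members that meet the orbit.

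**Step 1.** *Given invariant Borel functions $\varepsilon_n:X\to(0,\infty)$, $n\in\mathbb N$, there are Borel sets $E_n$ covering $X$ with $d_{E_n}<\varepsilon_n$.*

A Polish topology has a Polish refinement, with the same Borel sets, in which countably many given Borel sets are clopen. A sequence of such refinements generates another Polish topology with the same Borel sets [K, 13.1, 13.3]. Alternately enlarge a countable invariant algebra to contain a base, and refine the topology to make that algebra clopen. In the limit we get a Polish topology on $X$ with a base $\mathcal A$ that is a countable invariant algebra.

The map $x\mapsto\{A\in\mathcal A:x\in A\}$ embeds $X$ equivariantly and homeomorphically in the Stone space $S$. A Polish subspace of a metrizable space is $G_\delta$ [K, 3.11], so $X=\bigcap_kU_k$ for decreasing open sets $U_k\subseteq S$. Write $U_k$ as a disjoint union of clopen sets $\widehat{V_{k,j}}$, $j\in\mathbb N$. For each $k$, the sets $V_{k,j}$ partition $X$.

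For $x\notin W$ we have $\mu_x(X)=0$, since $X$ has no invariant probability measure. After discarding $W$, therefore,
$$\sum_jd_{V_{k,j}}(x)=\mu_x(U_k)\longrightarrow0\qquad(k\to\infty).$$
On each orbit, take the least $k$ for which this sum is less than $\varepsilon_0$. Put $j_0=0$, and let $j_n>j_{n-1}$ be least with $\sum_{j\ge j_n}d_{V_{k,j}}<\varepsilon_n$. On this orbit, let $E_n$ agree with $\bigcup_{j_n\le j<j_{n+1}}V_{k,j}$. Densities depend only on the part of a set in the given orbit, so $d_{E_n}<\varepsilon_n$.

**Step 2.** *There is a Borel set $A$ such that $\pi_A(x)$ has an infinite orbit for every $x$.*

This is a result of [T, §8], but here it has a quick proof. By Lemma 4(a), it suffices to make $d_A$ irrational. List the rationals as $r_0,r_1,\dots$. We construct Borel sets $A_n,M_n$, with $A_n\cap M_n=\emptyset$ and $M_n$ meeting every orbit, starting from $A_0=\emptyset$ and $M_0=X$.

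By Step 1, cover $X$ by sets $E_j$ of density less than $d_{M_n}/2$. On each orbit, let $M_{n+1}$ be the first nonempty $M_n\cap E_j$. Then $d_{M_{n+1}}<d_{M_n}/2$. So the two choices $A_{n+1}=A_n$ and $A_{n+1}=A_n\cup(M_n\setminus M_{n+1})$ give disjoint intervals
$$\big[\,d_{A_{n+1}},\ d_{A_{n+1}}+d_{M_{n+1}}\,\big].$$
On each orbit, make the first choice whose interval omits $r_n$. The set $A=\bigcup_nA_n$ satisfies $A_n\subseteq A\subseteq A_n\cup M_n$ for all $n$, so $d_A$ is everywhere irrational.

**Step 3. A compressible target.** Let $P\subseteq2^G$ be the set of points with infinite orbit. The Slaman–Steel marker lemma [KM, 6.7] says that a $G$-space with only infinite orbits has a decreasing sequence of Borel sets, each meeting every orbit, with empty intersection. Apply it to $P$, and on each orbit take the successive nonempty differences. This gives disjoint Borel sets $C_0,C_1,\dots\subseteq P$, each meeting every orbit.

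By Lemmas 2 and 3(a), after deleting a compressible set from $P$ and its small $\pi_A$-preimage from $X$, we have $P\preceq k_nC_n$ for invariant Borel functions $k_n:P\to\{1,2,\dots\}$.

Pull these sets, functions and injections back to $Y=P\times2^G$, keeping their names. Let $p_n:Y\to C_n$ be the $n$th injection with the level forgotten. Put
$$T=\{(y,w)\in Y:w(e)=1\},\qquad F_n=p_n^{-1}(T),\qquad H_n=p_n^{-1}(p_n(T)).$$
The injection gives $H_n\preceq k_n\,p_n(T)$. Choosing first preimages in $T$ gives $p_n(T)\preceq T$. Lemma 4(b), applied where $k_n$ is constant, yields
$$d_{H_n}\le k_nd_T\quad\text{a.e.} \tag{4}$$

We claim that the invariant Borel set
$$Z=\Big\{y\in Y:\ Gy\subseteq\bigcup_nF_n\ \text{ and }\ 2d_{F_n}(y)<d_{C_n}(y)\text{ for all }n\Big\}$$
is compressible. Divide $C_n$ by $F_n$. Where the quotient is at most 1 we have $C_n\preceq2F_n$, so that part of $Z$ is compressible by Lemma 4(b). Remove these parts for all $n$. Over the remainder $Z'$,
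$$2Z'\preceq\sum_n2F_n\preceq\sum_nC_n\preceq Z'.$$
So $Z'$ is compressible by Lemma 3(b), which proves the claim.

**Step 4. Mapping $X$ into $Z$.** Pull the same data back from $P$ to $X$ along $\pi_A$, obtaining $C'_n$, $k'_n$ and $p'_n:X\to C'_n$. For Borel $E\subseteq X$, let $\rho_E=(\pi_A,\pi_E):X\to Y$.

The maps $p'_n$ and $p_n$ move points by group elements given by the same function on $P$. Hence $\rho_E\circ p'_n=p_n\circ\rho_E$. Moreover, $\rho_E$ maps $(p'_n)^{-1}(x)$ onto $p_n^{-1}(\rho_Ex)$, since both fibers are parametrized by the set $I(\pi_Ax)$ defined from that function as in Lemma 1. Therefore
$$\rho_E^{-1}(F_n)=(p'_n)^{-1}(E),\qquad \rho_E^{-1}(H_n)=(p'_n)^{-1}(p'_n(E)).$$

Each $C'_n$ meets every orbit, so it has positive density. By Step 1, cover $X$ by sets $E_n$ with $2k'_nd_{E_n}<d_{C'_n}$. Put $B=\bigcup_np'_n(E_n)$. Since the $C'_n$ are disjoint,
$$\rho_B^{-1}(F_n)=(p'_n)^{-1}(p'_n(E_n))=\rho_{E_n}^{-1}(H_n).$$
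This set contains $E_n$, so the sets $F_n$ cover $\rho_B(X)$. For each $n$, discard the $\rho_{E_n}$-preimage of the exceptional set in (4), which is small. Then (2) and (4) give
$$2d_{F_n}\circ\rho_B=2d_{H_n}\circ\rho_{E_n}\le2k'_nd_{E_n}<d_{C'_n}=d_{C_n}\circ\rho_B .$$
Thus $\rho_B$ maps what remains of $X$ into $Z$. So $X$ is small, and Theorem B follows from Lemma 1. ∎
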